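\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Notation}[Theorem]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\mathrm{cp}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\NL}{\mathcal{N}}

\begin{document}

\title[A conjecture of Fomin, Fulton, Li and Poon]{Cut and paste on octahedron arrays and a conjecture of Fomin, Fulton, Li and Poon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
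Fomin, Fulton, Li and Poon defined an operation $(\lambda,\mu)\mapsto(\lambda^*,\mu^*)$ on pairs of partitions and conjectured that $s_{\lambda^*}s_{\mu^*}-s_\lambda s_\mu$ is Schur positive. We prove this conjecture, together with its extension to skew shapes proposed by Bergeron, Biagioli and Rosas. Both are special cases of a family of inequalities between products of skew Schur functions, indexed by the chains of $\mathbb{Z}^2$. The proof is an explicit injection, obtained by composing cut and paste involutions on solutions of the tropical octahedron recurrence. We deduce the same inequality for the Newell--Littlewood numbers.
\end{abstract}

\maketitle

\section*{Introduction}

The Littlewood--Richardson coefficients are the structure constants of the ring of symmetric functions in the Schur basis. Many rules compute them, but it is usually hard to decide whether one product of Schur functions dominates another coefficient by coefficient. Fomin, Fulton, Li and Poon \cite{FFLP} met two questions of this kind in their work on eigenvalues and singular values of matrices. The first, about sorting the parts of two partitions, was settled by Lam, Postnikov and Pylyavskyy \cite{LPP} using the Temperley--Lieb immanants of Rhoades and Skandera \cite{RS}. The second \cite[Conjecture 5.1]{FFLP} concerns the \textit{$*$-operation}
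\begin{align*}
\lambda^*_k&=\lambda_k-k+\#\{l\geq 1\mid \mu_l-l\geq\lambda_k-k\},\\
\mu^*_l&=\mu_l-l+1+\#\{k\geq 1\mid \lambda_k-k>\mu_l-l\},
\end{align*}
and predicts that $s_{\lambda^*}s_{\mu^*}-s_\lambda s_\mu$ is Schur positive. Bergeron, Biagioli and Rosas \cite{BBR} verified this for several infinite families of pairs, reduced the case of bounded height to a finite check, and extended the conjecture to skew shapes. To our knowledge, both conjectures have remained open.
\smallskip

Here we prove both of them (Theorem~\ref{thm:star}). They follow from a more general result, Theorem~\ref{thm:main}, which attaches a Schur positivity inequality to every chain in $\Z^2$. Chains with one element give the cell transfer inequality of \cite{LPP}. Chains contained in a vertical line give log-concavity inequalities of the kind recently proved by Speyer \cite{Sp} and, for skew shapes, by Le and Nguyen \cite{LN}. The $*$-operation comes from a staircase along the diagonal.
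\smallskip

Our construction resembles the cut and paste method used by Biagioli, Fatabbi and Sasso \cite{BFS} to prove that their diagram calculus for affine Temperley--Lieb algebras is faithful. They measure a diagram by its intersections with vertical lines, and take it apart one innermost edge at a time, by steps whose outcome is uniquely determined. In our setting, a pair of partitions has a Temperley--Lieb diagram, and the $*$-operation moves as many boxes as the intersection numbers of this diagram prescribe. We treat the edges one level at a time. For each level we cut a Littlewood--Richardson array along a curve joining the ends of those edges, and paste one side back after a reflection. Each such step is an involution, so the composite is injective.
\smallskip

Other tools come from earlier work on Schur positivity and on random surfaces. Our arrays are the solutions of the octahedron recurrence studied in \cite{KTW,HK}. Two consecutive levels of an array form what Speyer calls a \textit{skep} \cite{Sp}; see \cite{LN} for the skew version. It is Speyer's observation that, once one level is fixed, the next is subject only to difference constraints. Reflecting clusters of a function subject to such constraints is a standard device in probability \cite{Sh,CP}. The inequalities of \cite{LPP,Sp,LN} involve one alignment of the rows of $\lambda$ with those of $\mu$, whereas the $*$-operation involves all alignments at once. Moreover, its individual steps need not increase the product (Example~\ref{ex:decrease}). The new ingredient is a property of arrays which survives the passage from one alignment to the next and keeps every cut in the right place (Proposition~\ref{prop:descend}).
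\smallskip

The plan is the following. Section~\ref{sec:star} fixes the notation and describes the diagram of a pair of partitions. Section~\ref{sec:arrays} introduces octahedron arrays, and Section~\ref{sec:admissible} shows that the admissible ones count Littlewood--Richardson coefficients. The cut and paste operation is studied in Section~\ref{sec:cp}, and the main theorems are proved in Section~\ref{sec:injection}. Section~\ref{sec:NL} passes to orthogonal and symplectic groups, and Section~\ref{sec:further} lists some questions. Apart from Section~\ref{sec:NL}, the only result that we quote is the Littlewood--Richardson rule.

\section{Skew shapes and the $*$-operation}\label{sec:star}

We refer to \cite[Chapter I]{Mac} for symmetric functions. We write $f\leq_s g$ if $g-f$ is a nonnegative linear combination of Schur functions. It will be convenient to index rows by all the integers.

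\begin{Definition}
A \textit{profile} is a weakly decreasing sequence of integers $\lambda=(\lambda_k)_{k\in\Z}$. A \textit{skew shape} $\lambda/\alpha$ is a pair of profiles with $\alpha_k\leq\lambda_k$ for all $k$, and $\alpha_k=\lambda_k$ for all but finitely many $k$. Row $k$ is \textit{empty} if $\alpha_k=\lambda_k$.
\end{Definition}

The set $\{(k,m)\mid \alpha_k<m\leq\lambda_k\}$ is a translate of an ordinary skew diagram, and $s_{\lambda/\alpha}$ denotes its skew Schur function. A finite collection of partitions is regarded as a collection of profiles by setting all the entries of index $k\leq0$ equal to one integer $M$, at least as large as every part.

We use the Littlewood--Richardson rule \cite[I.9]{Mac} in the following form, obtained by applying it to the disjoint union of two shapes.

\begin{Proposition}\label{prop:LR}
The coefficient of $s_\nu$ in $s_{\lambda/\alpha}s_{\mu/\beta}$ is the number of pairs of semistandard tableaux of shapes $\lambda/\alpha$ and $\mu/\beta$, of total content $\nu$, with the following property. List the rows of the first tableau from the top, followed by those of the second. Then, for all $j$ and $m$, the number of letters $j+1$ in the first $m$ rows is at most the number of letters $j$ in the first $m-1$ rows.
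\end{Proposition}

We now describe the $*$-operation by means of a diagram. This description guides the construction of Section~\ref{sec:injection}, but the proofs do not depend on it. Given partitions $\lambda$ and $\mu$, set $a_k=\lambda_k-k$ and $b_l=\mu_l-l$ for $k,l\geq1$, and
$$H(i):=\#\{k\mid a_k>i\}-\#\{l\mid b_l>i\}\qquad (i\in\Z).$$
The function $H$ has finite support and its increments lie in $\{-1,0,1\}$. For every $m\geq1$ and every maximal interval $[i_1,i_2]$ on which $H\geq m$, or on which $H\leq -m$, draw an edge from $i_1$ to $i_2+1$. These edges form a non-crossing matching $D(\lambda,\mu)$, and exactly $|H(i)|$ of them meet the vertical line $i+1/2$. The definition of the $*$-operation becomes
$$\lambda^*_k=\lambda_k-H(a_k-1),\qquad \mu^*_l=\mu_l+H(b_l).$$

\begin{Example}
Let $\lambda=(5,5,1)$ and $\mu=(2,2,2,2)$. The values of $H$ on $[-4,3]$ are $-1,-1,-1,0,1,2,2,1$, and the edges of $D(\lambda,\mu)$ are $\{1,3\}$, $\{0,4\}$ and $\{-4,-1\}$. The innermost edge $\{1,3\}$ moves a box from $\lambda_2$ to $\mu_1$. The edge $\{0,4\}$ moves a box from $\lambda_1$ to $\mu_1$ and one from $\lambda_2$ to $\mu_2$. The last edge moves a box from $\mu_4$ to $\lambda_3$. Hence $\lambda^*=(4,3,2)$ and $\mu^*=(4,3,2,1)$. Neither the row sums $\lambda_k+\mu_k$ nor the multiset of parts is preserved.
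\end{Example}

\section{Octahedron arrays}\label{sec:arrays}

Fix $N\geq1$ and consider the strip $P=\Z\times\{0,\ldots,N\}$. Two vertices of $P$ are \textit{neighbors} if their difference is a unit vector. The \textit{boundary} $\partial P$ consists of the vertices $(i,0)$ and $(i,N)$. For $t\in\Z$ we set
$$E_t:=\{(i,j)\in P\mid i+j\equiv t \bmod 2\}.$$
The phrase ``the square $u,p,w,p'$'' refers to a unit square in $P$ whose vertices are $u,p,w,p'$ in cyclic order. If two opposite vertices of a unit square of $\Z^2$ lie in $P$, then so do the other two.

\begin{Definition}
An \textit{array} is an integer valued function $F(u,t)$, defined for $t\in\Z$ and $u\in E_t$, such that for all $t$ and all $u\in E_{t+1}$
\begin{equation}\label{eq:oct}
F(u,t+1)+F(u,t-1)=\max_e\big(F(u+e,t)+F(u-e,t)\big),
\end{equation}
where $e$ runs over the unit vectors with $u+e,u-e\in P$. The function $F(\cdot,t)$ is the \textit{level} $t$ of $F$. The \textit{slope} of $F$ at level $t$ is
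$$\xi^F_t(u):=F(u,t+1)-F(u,t-1)\qquad(u\in E_{t+1}).$$
\end{Definition}

Two consecutive levels of an array can be chosen freely, and they determine all the others. On $\partial P$ only the horizontal direction contributes to \eqref{eq:oct}.

For each $t$ we consider two systems of inequalities.
\begin{itemize}
\item[($S_t$)] For every square $u,p,w,p'$ with $u,w\in E_{t+1}$,
$$F(u,t-1)+F(w,t+1)\leq F(p,t)+F(p',t).$$
\item[($P_t$)] For all neighbors $p\in E_t$ and $u\in E_{t+1}$, and every unit vector $e$ orthogonal to $u-p$ with $u+e,p-e\in P$,
$$F(u+e,t)+F(p-e,t+1)\leq F(p,t)+F(u,t+1).$$
\end{itemize}
Each square contributes two inequalities to $(S_t)$, since $u$ and $w$ can be exchanged. The next lemma is a form of the propagation of the hive inequalities \cite{KTW,HK,Sp}.

\begin{Lemma}\label{lem:propagate}
If an array satisfies one of the systems $(S_t)$ or $(P_t)$ for one value of $t$, then it satisfies both for every $t$.
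\end{Lemma}

\begin{proof}
Eliminate $F(u,t-1)$ by means of \eqref{eq:oct}. The inequality of $(S_t)$ for the square $u,p,w,p'$ is then equivalent to the inequalities
$$F(u+e,t)+F(u-e,t)+F(w,t+1)\leq F(p,t)+F(p',t)+F(u,t+1),$$
one for each pair $\pm e$ with $u\pm e\in P$. Choose the sign of $e$, and the names of $p$ and $p'$, so that $u-e=p'$. Then $w=p-e$, and we obtain the inequality of $(P_t)$ for $(p,u,e)$. Every inequality of $(P_t)$ arises in this way, from the square with opposite vertices $u$ and $p-e$. Thus $(S_t)$ and $(P_t)$ are equivalent.

Both \eqref{eq:oct} and $(S_t)$ are symmetric in the levels $t+1$ and $t-1$. So $(S_t)$ is also equivalent to the inequalities
\begin{equation}\label{eq:lower}
F(u+e,t)+F(p-e,t-1)\leq F(p,t)+F(u,t-1).
\end{equation}
Renaming $(p,u,e)$ as $(u,p,-e)$ shows that these form the system $(P_{t-1})$.
\end{proof}

\begin{Definition}
An array is \textit{concave} if it satisfies the equivalent conditions of Lemma~\ref{lem:propagate}.
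\end{Definition}

\begin{Lemma}\label{lem:two}
Let $F$ be a concave array, let $p\in E_t$, and let $e$ be a unit vector with $p+e\in P$. Then
\begin{enumerate}
\item $\xi^F_{t+1}(p)\leq\xi^F_t(p+e)$;
\item $F(p+e,t+1)+F(p-e,t-1)\leq 2F(p,t)$, provided that $p-e\in P$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Since $N\geq 1$, there is a unit vector $e'$ orthogonal to $e$ with $p+e'\in P$. Put $u=p+e$, $w=p+e'$ and $p'=p+e+e'$. For (1), add the inequalities
\begin{align*}
F(p,t+2)+F(p',t)&\leq F(u,t+1)+F(w,t+1),\\
F(u,t-1)+F(w,t+1)&\leq F(p,t)+F(p',t),
\end{align*}
which belong to $(S_{t+1})$ and $(S_t)$. For (2), add
\begin{align*}
F(u,t+1)+F(w,t-1)&\leq F(p,t)+F(p',t),\\
F(p',t)+F(p-e,t-1)&\leq F(p,t)+F(w,t-1).
\end{align*}
The first belongs to $(S_t)$, and the second is \eqref{eq:lower} for the neighbors $p$ and $w$.
\end{proof}

\section{Admissible arrays}\label{sec:admissible}

In this section we relate arrays to tableaux. We use a second system of coordinates on the domain of an array:
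$$F[x,y,j]:=F\big((x+y-j,\,j),\,x-y\big)\qquad(x,y\in\Z,\ 0\leq j\leq N).$$
For $j=0$ and $j=N$, the recurrence \eqref{eq:oct} reads
$$F[x+1,y,j]+F[x,y+1,j]=F[x,y,j]+F[x+1,y+1,j].$$
Hence the following differences do not depend on the coordinate that is kept fixed:
\begin{align*}
\lambda_x&:=F[x,y,N]-F[x-1,y,N], & \alpha_x&:=F[x,y,0]-F[x-1,y,0],\\
\mu_y&:=F[x,y,N]-F[x,y-1,N], & \beta_y&:=F[x,y,0]-F[x,y-1,0].
\end{align*}
We call $(\lambda,\mu)$ the \textit{outer pair} and $(\alpha,\beta)$ the \textit{inner pair} of $F$.

\begin{Notation}\label{not:boundary}
The vertices of $E_{s+1}\cap\partial P$ are
$$u^{\rm out}_{s,l}:=(2l+s-1-N,\,N)\quad\text{and}\quad u^{\rm in}_{s,l}:=(2l+s-1,\,0)\qquad(l\in\Z).$$
With $x=l+s-1$ and $y=l-1$ we have
\begin{equation}\label{eq:bdvalues}
F(u^{\rm out}_{s,l},s+1)=F[x,y,N]+\lambda_{l+s},\qquad F(u^{\rm out}_{s,l},s-1)=F[x,y,N]+\mu_l,
\end{equation}
and similarly for the inner pair. In particular,
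\begin{equation}\label{eq:bdslope}
\xi^F_s(u^{\rm out}_{s,l})=\lambda_{l+s}-\mu_l,\qquad \xi^F_s(u^{\rm in}_{s,l})=\alpha_{l+s}-\beta_l.
\end{equation}
\end{Notation}

Fix $t$. The points $(x,y)$ with $x-y\in\{t,t+1\}$ form a zigzag path, namely $z_{2m}=(m+t,m)$ and $z_{2m+1}=(m+t+1,m)$ for $m\in\Z$. Put
$$f_m(j):=F[z_m,j],\qquad r_m(j):=f_m(j)-f_{m-1}(j),\qquad n_m(j):=f_m(j)-f_m(j-1).$$
The steps of the zigzag increase $x$ and $y$ alternately. If step $m$ raises $x$ to the value $k$, then $(r_m(0),r_m(N))=(\alpha_k,\lambda_k)$. If it raises $y$ to the value $l$, then $(r_m(0),r_m(N))=(\beta_l,\mu_l)$. In either case we refer to this row as \textit{row $m$ of the zigzag}.

\begin{Lemma}\label{lem:zigzag}
An array is concave if and only if, for all $m\in\Z$,
\begin{align*}
&{\rm(Z1)}&& r_m(j-1)\leq r_m(j) &&(1\leq j\leq N),\\
&{\rm(Z2)}&& r_{m+1}(j)\leq r_{m-1}(j-1) &&(1\leq j\leq N),\\
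&{\rm(Z3)}&& n_m(j+1)\leq n_{m-1}(j) &&(1\leq j<N),\\
&{\rm(Z4)}&& r_{m+1}(j+1)+n_m(j+1)\leq r_{m-1}(j-1)+n_{m-1}(j) &&(1\leq j<N).
\end{align*}
\end{Lemma}

\begin{proof}
We write out $(P_t)$. The value $f_m(j)$ sits at the vertex $(m+t-j,j)$ of $P$, so in the coordinates $(m,j)$ the unit vectors are $\pm(1,0)$ and $\pm(1,1)$. The neighbors $(m-1,j-1)$ and $(m,j)$ give
\begin{align*}
f_{m-1}(j)+f_m(j-1)&\leq f_{m-1}(j-1)+f_m(j),\\
f_{m+1}(j)+f_{m-2}(j-1)&\leq f_{m-1}(j-1)+f_m(j),
\end{align*}
which are (Z1) and (Z2). The neighbors $(m-1,j)$ and $(m,j)$ give
\begin{align*}
f_{m-1}(j-1)+f_m(j+1)&\leq f_{m-1}(j)+f_m(j),\\
f_{m+1}(j+1)+f_{m-2}(j-1)&\leq f_{m-1}(j)+f_m(j),
\end{align*}
which are (Z3) and (Z4).
\end{proof}

Condition (Z1), applied for all $t$, says that in a concave array the difference $F[x,y,j]-F[x,y,j-1]$ is weakly increasing in $x$ and in $y$. Therefore the condition in the next definition holds for every $t$ as soon as it holds for one.

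\begin{Definition}
Let $\nu$ be a partition with at most $N$ parts. A concave array $F$ is \textit{admissible of weight $\nu$} if, for $1\leq j\leq N$,
$$F[y+t,y,j]-F[y+t,y,j-1]=\begin{cases}0&\text{for } y\ll0,\\ \nu_j&\text{for } y\gg0.\end{cases}$$
\end{Definition}

Note that this condition involves only the level $t$ of $F$.

\begin{Proposition}\label{prop:count}
Let $\nu$ be a partition with at most $N$ parts.
\begin{enumerate}
\item If an admissible array has outer pair $(\lambda,\mu)$ and inner pair $(\alpha,\beta)$, then $\lambda/\alpha$ and $\mu/\beta$ are skew shapes.
\item Let $\lambda/\alpha$ and $\mu/\beta$ be skew shapes. The number of admissible arrays of weight $\nu$ with outer pair $(\lambda,\mu)$ and inner pair $(\alpha,\beta)$, counted up to an additive constant, is the coefficient of $s_\nu$ in $s_{\lambda/\alpha}s_{\mu/\beta}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
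By (Z1) and (Z2) we have $r_m(0)\leq r_m(N)$ and
$$r_{m+1}(N)\leq r_{m-1}(N-1)\leq r_{m-1}(N),\qquad r_{m+1}(0)\leq r_{m+1}(1)\leq r_{m-1}(0).$$
Moreover,
\begin{equation}\label{eq:letters}
r_m(j)-r_m(j-1)=n_m(j)-n_{m-1}(j),
\end{equation}
so that $\sum_m(r_m(N)-r_m(0))=|\nu|$ is finite. This proves (1).

For (2), take $t$ so large that along the zigzag all the nonempty rows of $\lambda/\alpha$ come before those of $\mu/\beta$, and no two consecutive rows are both nonempty. An array is the same thing as a choice of the numbers $f_m(j)$. If (Z1) holds, fill row $m$ of the zigzag, in weakly increasing order, with $r_m(j)-r_m(j-1)$ letters $j$ for each $j$. By \eqref{eq:letters} and the condition for $m\ll0$, the number $n_m(j)$ counts the letters $j$ in the rows up to $m$. Hence the filling determines the array up to an additive constant, and every filling with weakly increasing rows occurs. The condition for $m\gg0$ says that the content is $\nu$. Condition (Z2) says that the columns of both shapes are strictly increasing, and (Z3) is the condition in Proposition~\ref{prop:LR}.

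It remains to see that (Z4) follows from the other three conditions. If row $m+1$ is empty, then $r_{m+1}(j+1)=r_{m+1}(j)$, and (Z4) is the sum of (Z2) and (Z3). Otherwise row $m$ is empty, so $n_m=n_{m-1}$, and \eqref{eq:letters} gives
$$r_{m+1}(j+1)+n_m(j+1)=r_{m+1}(j)+n_{m+1}(j+1)\leq r_{m-1}(j-1)+n_m(j),$$
again by (Z2) and (Z3).
\end{proof}

\section{Clusters and the cut and paste operation}\label{sec:cp}

A \textit{center} is a point $v=(s,c)\in\Z^2$. Centers are ordered componentwise. The first coordinate selects a level, and the second a value of the slope.

Let $G$ be a concave array, and write $\xi=\xi^G_s$. For $u\in E_{s+1}$, the sum $\Sigma(u):=G(u,s+1)+G(u,s-1)$ depends only on the level $s$ of $G$, by \eqref{eq:oct}. The same is true of
$$\kappa(u,w):=2G(p,s)+2G(p',s)-\Sigma(u)-\Sigma(w),$$
defined for each square $u,p,w,p'$ with $u,w\in E_{s+1}$. In these terms the system $(S_s)$ reads
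\begin{equation}\label{eq:lipschitz}
|\xi(u)-\xi(w)|\leq\kappa(u,w).
\end{equation}

\begin{Definition}
Two opposite vertices $u,w\in E_{s+1}$ of a square are \textit{linked} at $v=(s,c)$ in $G$ if
$$|\xi(u)-c|+|\xi(w)-c|>\kappa(u,w).$$
The connected components of the resulting graph on $E_{s+1}$ are the \textit{$v$-clusters} of $G$.
\end{Definition}

\begin{Definition}[Cut and paste operation]\label{def:cp}
Let $v=(s,c)$ be a center and let $S\subseteq E_{s+1}$. The array $\cp_{v,S}(G)$ is obtained from the concave array $G$ as follows.
\begin{enumerate}
\item[(cp1)] Keep the level $s$, and cut out the union $K$ of the $v$-clusters that meet $S$.
\item[(cp2)] For $u\in K$, replace the values $G(u,s+1)$ and $G(u,s-1)$ by $G(u,s-1)+c$ and $G(u,s+1)-c$, respectively. For $u\notin K$, keep them.
\item[(cp3)] Compute the remaining levels from \eqref{eq:oct}.
\end{enumerate}
\end{Definition}

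Step (cp2) preserves $\Sigma(u)$, so the result is an array. Its effect on the outer and inner pairs is described by the following operation.

\begin{Definition}
Let $(\lambda,\mu)$ be a pair of integer sequences indexed by $\Z$, let $v=(s,c)$ and let $I\subseteq\Z$. The \textit{swap} $\sw_{v,I}(\lambda,\mu)$ is the pair obtained by replacing
$$(\lambda_{l+s},\,\mu_l)\quad\text{by}\quad(\mu_l+c,\,\lambda_{l+s}-c)\qquad\text{for every } l\in I.$$
\end{Definition}

\begin{Lemma}\label{lem:involution}
Fix $v=(s,c)$ and $S\subseteq E_{s+1}$.
\begin{enumerate}
\item The map $\cp_{v,S}$ is an involution on the set of admissible arrays of weight $\nu$. It commutes with the addition of constants and preserves the links at $v$.
\item The outer pair of $\cp_{v,S}(G)$ is obtained from that of $G$ by $\sw_{v,I}$, where $I=\{l\mid u^{\rm out}_{s,l}\in K\}$. The same holds for the inner pair, with $u^{\rm in}_{s,l}$ in place of $u^{\rm out}_{s,l}$.
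\end{enumerate}
\end{Lemma}

\begin{proof}
The operation keeps $\kappa$, and it changes the sign of $\xi-c$ on $K$. Hence it preserves $|\xi-c|$, the links and the set $K$. If $u$ and $w$ are both in $K$ or both outside $K$, then the left side of \eqref{eq:lipschitz} does not change. Otherwise $u$ and $w$ are not linked, and the new left side is at most $|\xi(u)-c|+|\xi(w)-c|\leq\kappa(u,w)$. So the new array satisfies $(S_s)$ and is concave. It is admissible of weight $\nu$ because the level $s$ is unchanged. A second application restores the levels $s$ and $s+1$, and hence $G$. Constants affect neither $\xi$ nor $\kappa$. This proves (1), and (2) follows from \eqref{eq:bdvalues}.
\end{proof}

A cluster that meets $S$ may reach the boundary at other vertices too. The rest of this section provides a way to prevent this throughout a sequence of operations at different centers.

\subsection{Adapted arrays}

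Fix a concave array $F$. For each center $v=(s,c)$ put
$$A_v:=\{u\in E_{s+1}\mid \xi^F_s(u)>c\}.$$
These sets always refer to $F$, even after other arrays have been derived from it.

\begin{Definition}\label{def:adapted}
A concave array $G$ is \textit{adapted to $F$ at $v=(s,c)$} if it satisfies the following conditions.
\begin{itemize}
\item[(A1)] For every $w\in E_{s+1}\setminus A_v$ we have $G(w,s\pm1)=F(w,s\pm1)$, and $G(p,s)=F(p,s)$ for all the neighbors $p$ of $w$.
\item[(A2)] For every square $u,p,w,p'$ with $u\in A_v$ and $w\in E_{s+1}\setminus A_v$,
$$G(u,s-1)+G(w,s-1)+c\leq G(p,s)+G(p',s).$$
\end{itemize}
\end{Definition}

\begin{Lemma}\label{lem:adapted}
Let $v=(s,c)$ be a center.
\begin{enumerate}
\item The array $F$ is adapted to itself at $v$.
\item If $G$ is adapted to $F$ at $v$, then $A_v$ is a union of $v$-clusters of $G$.
\item If $G$ is adapted to $F$ at $v$ and $S\subseteq A_v$, then $\cp_{v,S}(G)$ is adapted to $F$ at $v$.
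\end{enumerate}
\end{Lemma}

\begin{proof}
For $u\in A_v$ we have $F(u,s-1)+c<F(u,s+1)$, so (A2) for $F$ follows from $(S_s)$. This proves (1).

Suppose that a concave array $G$ satisfies (A1), put $\xi=\xi^G_s$, and take a square as in (A2). Then $\xi(w)\leq c$. So $u$ and $w$ are not linked exactly when
$$\xi(u)-\xi(w)\leq\kappa(u,w)\qquad\text{and}\qquad 2c-\xi(u)-\xi(w)\leq\kappa(u,w).$$
The first inequality holds by \eqref{eq:lipschitz}. The second is the inequality of (A2), because $\Sigma-\xi=2G(\cdot,s-1)$. Thus, in the presence of (A1), condition (A2) says that no link joins $A_v$ to its complement. This proves (2).

In (3), the set $K$ of Definition~\ref{def:cp} is contained in $A_v$ by (2), so (A1) is preserved. The links are preserved as well, and therefore so is (A2).
\end{proof}

The next result is the key step of the paper.

\begin{Proposition}\label{prop:descend}
If $G$ is adapted to $F$ at $v'$, then it is adapted to $F$ at every center $v\leq v'$.
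\end{Proposition}

\begin{proof}
Let $v=(s,c)$. It is enough to treat $v'=(s,c+1)$ and $v'=(s+1,c)$. Write $A=A_v$ and $A'=A_{v'}$.
\smallskip

Let $v'=(s,c+1)$. Then $A'\subseteq A$, so (A1) at $v'$ implies (A1) at $v$. Take a square $u,p,w,p'$ with $u\in A$ and $w\notin A$. If $u\in A'$, then the inequality of (A2) at $v'$ is stronger than the one we need. If $u\notin A'$, then $G$ and $F$ agree on the four values involved, and we apply Lemma~\ref{lem:adapted}(1).
\smallskip

Now let $v'=(s+1,c)$, so that $A'\subseteq E_s$. Take $w\in E_{s+1}\setminus A$. By Lemma~\ref{lem:two}(1), every neighbor $p$ of $w$ satisfies $\xi^F_{s+1}(p)\leq\xi^F_s(w)\leq c$, that is, $p\notin A'$. By (A1) at $v'$, we get $G(p,s)=F(p,s)$ for all these $p$, and also $G(w,s+1)=F(w,s+1)$. Then \eqref{eq:oct} gives $G(w,s-1)=F(w,s-1)$. So (A1) holds at $v$.

To prove (A2), take a square $u,p,w,p'$ with $u\in A$ and $w\notin A$. As we have just seen, $p,p'\notin A'$. Choose $e$ attaining the maximum in the recurrence \eqref{eq:oct} for $G$ at $u$ and $t=s$. Changing the sign of $e$ and exchanging $p$ with $p'$ if necessary, we may assume that $u-e=p$. Then $w=p'-e$. Put $q=u+e$. Since
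$$G(u,s-1)=G(p,s)+G(q,s)-G(u,s+1),$$
the inequality to be proved is
\begin{equation}\label{eq:goal}
G(q,s)+G(w,s-1)+c\leq G(u,s+1)+G(p',s).
\end{equation}
There are two cases.
\begin{itemize}
\item[(a)] Suppose that $q\notin A'$. By (A1) at $v'$ and at $v$, the arrays $G$ and $F$ agree on the four values in \eqref{eq:goal}. For $F$, the inequality \eqref{eq:goal} follows from Lemma~\ref{lem:adapted}(1) together with
$$F(p,s)+F(q,s)-F(u,s+1)\leq F(u,s-1),$$
which is a consequence of \eqref{eq:oct}.
\item[(b)] Suppose that $q\in A'$, and put $z=p'+e$. Since $p'\notin A'$, condition (A2) at $v'$ applies to the square $q,u,p',z$ and gives
$$G(q,s)+G(p',s)+c\leq G(u,s+1)+G(z,s+1).$$
Lemma~\ref{lem:two}(2), applied to $G$ at $p'$, gives
$$G(z,s+1)+G(w,s-1)\leq 2G(p',s).$$
The sum of these two inequalities is \eqref{eq:goal}.\qedhere
\end{itemize}
\end{proof}

\section{The injection}\label{sec:injection}

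\subsection{Inequalities attached to chains}

For a pair of profiles $(\lambda,\mu)$ and a center $v=(s,c)$, put
$$I_v(\lambda,\mu):=\{l\in\Z\mid\lambda_{l+s}-\mu_l>c\}.$$

\begin{Definition}\label{def:chain}
A \textit{chain} is a finite sequence of centers $\bv=(v_1,\ldots,v_r)$ with $v_1\geq\cdots\geq v_r$. Given a pair of profiles $(\lambda,\mu)$, we define
$$(\lambda^\bv,\mu^\bv):=\sw_{v_r,I_r}\circ\cdots\circ\sw_{v_1,I_1}(\lambda,\mu),\qquad\text{where } I_m=I_{v_m}(\lambda,\mu).$$
\end{Definition}

We stress that all the sets $I_m$ are computed from the initial pair, and not from the pair to which the $m$-th swap is applied.

\begin{Theorem}\label{thm:main}
Let $\lambda/\alpha$ and $\mu/\beta$ be skew shapes and let $\bv$ be a chain. Let $(\lambda^\bv,\mu^\bv)$ and $(\alpha^\bv,\beta^\bv)$ be obtained from $(\lambda,\mu)$ and $(\alpha,\beta)$ as in Definition~\ref{def:chain}. Then $\lambda^\bv/\alpha^\bv$ and $\mu^\bv/\beta^\bv$ are skew shapes, and
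$$s_{\lambda/\alpha}\,s_{\mu/\beta}\ \leq_s\ s_{\lambda^\bv/\alpha^\bv}\,s_{\mu^\bv/\beta^\bv}.$$
\end{Theorem}

\begin{proof}
Fix a partition $\nu$, and take $N\geq1$ at least equal to its number of parts. For $v_m=(s,c)$ put
$$S_m:=\{u^{\rm out}_{s,l}\mid l\in I_{v_m}(\lambda,\mu)\}\cup\{u^{\rm in}_{s,l}\mid l\in I_{v_m}(\alpha,\beta)\}.$$
These sets depend only on the shapes and on the chain. By Lemma~\ref{lem:involution}(1), the map
$$\Theta:=\cp_{v_r,S_r}\circ\cdots\circ\cp_{v_1,S_1}$$
is a permutation of the set of all admissible arrays of weight $\nu$, and it commutes with the addition of constants.

Let $F$ be such an array, with outer pair $(\lambda,\mu)$ and inner pair $(\alpha,\beta)$. By \eqref{eq:bdslope},
$$S_m=A_{v_m}\cap\partial P,$$
where the sets $A_v$ refer to $F$. Put $G_0=F$ and $G_m=\cp_{v_m,S_m}(G_{m-1})$. We claim that $G_{m-1}$ is adapted to $F$ at $v_m$ for every $m$. For $m=1$ this is Lemma~\ref{lem:adapted}(1). If it holds for some $m<r$, then $G_m$ is adapted at $v_m$ by Lemma~\ref{lem:adapted}(3), and hence at $v_{m+1}$ by Proposition~\ref{prop:descend}.

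By the claim and Lemma~\ref{lem:adapted}(2), the set $K$ cut out at step $m$ satisfies $S_m\subseteq K\subseteq A_{v_m}$. Hence $K\cap\partial P=S_m$. By Lemma~\ref{lem:involution}(2), the array $\Theta(F)$ has outer pair $(\lambda^\bv,\mu^\bv)$ and inner pair $(\alpha^\bv,\beta^\bv)$.

Since $s_{\lambda/\alpha}s_{\mu/\beta}\neq0$, an array $F$ as above exists for some $\nu$. So the new pairs form skew shapes, by Proposition~\ref{prop:count}(1). Finally, $\Theta$ is injective, and Proposition~\ref{prop:count}(2) gives the required inequality between the coefficients of $s_\nu$.
\end{proof}

Two consecutive swaps on the same level amount to a transfer of boxes. This gives a family of inequalities in closed form.

\begin{Corollary}\label{cor:transfer}
Let $C\subset\Z$ be finite and let $\sigma:C\to\Z$ be weakly increasing. For a pair of profiles $(\lambda,\mu)$ define
\begin{align*}
\widetilde\lambda_k&:=\lambda_k-\#\{c\in C\mid\lambda_k-\mu_{k-\sigma(c)}>c\},\\
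\widetilde\mu_l&:=\mu_l+\#\{c\in C\mid\lambda_{l+\sigma(c)}-\mu_l>c\}.
\end{align*}
If $\lambda/\alpha$ and $\mu/\beta$ are skew shapes, then so are $\widetilde\lambda/\widetilde\alpha$ and $\widetilde\mu/\widetilde\beta$, and
$$s_{\lambda/\alpha}\,s_{\mu/\beta}\ \leq_s\ s_{\widetilde\lambda/\widetilde\alpha}\,s_{\widetilde\mu/\widetilde\beta}.$$
\end{Corollary}

\begin{proof}
List the centers $(\sigma(c),c+1),(\sigma(c),c)$ for $c\in C$, in decreasing order of $c$. Since $\sigma$ is weakly increasing, they form a chain $\bv$. Fix $c$ and put $s=\sigma(c)$. It suffices to show that the two swaps attached to $c$ move one box from $\lambda_{l+s}$ to $\mu_l$ for each $l\in I_{(s,c)}(\lambda,\mu)$, and do nothing else. Then $(\lambda^\bv,\mu^\bv)=(\widetilde\lambda,\widetilde\mu)$, the same holds for $(\alpha,\beta)$, and Theorem~\ref{thm:main} applies.

Let $(a,b)$ be the entries in the positions of $\lambda_{l+s}$ and $\mu_l$ just before these two swaps. If $\lambda_{l+s}-\mu_l\leq c$, neither swap acts on them. If $\lambda_{l+s}-\mu_l>c+1$, both act, and
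$$(a,b)\longmapsto(b+c+1,\,a-c-1)\longmapsto(a-1,\,b+1).$$

Suppose that $\lambda_{l+s}-\mu_l=c+1$, so that only the second swap acts. An earlier swap has a center $(s',c')\geq(s,c+1)$. Since $\lambda$ and $\mu$ are weakly decreasing, both $\lambda_{l+s'}-\mu_l$ and $\lambda_{l+s}-\mu_{l+s-s'}$ are at most $c+1\leq c'$. So no earlier swap has touched the two entries, and $a-b=c+1$. The second swap sends $(a,b)$ to $(b+c,a-c)=(a-1,b+1)$.
\end{proof}

\begin{Remark}
Two special cases are not new. For $r=1$, Theorem~\ref{thm:main} replaces two suitably translated shapes by their meet and their join, which is the cell transfer theorem of \cite{LPP}. For $\sigma=0$, Corollary~\ref{cor:transfer} moves $g(\lambda_k-\mu_k)$ boxes in row $k$, where $g$ is a function with increments $0$ and $1$. Inequalities of this kind are proved in \cite{Sp,LN}.
\end{Remark}

\subsection{The two conjectures}

We now specialize to $\sigma(c)=c$. In the notation of Section~\ref{sec:star}, a value $c\geq 0$ then accounts for the edges of $D(\lambda,\mu)$ along which $H$ passes from $c$ to $c+1$.

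\begin{Theorem}\label{thm:star}
Let $\alpha\subseteq\lambda$ and $\beta\subseteq\mu$ be partitions, and let $(\lambda^*,\mu^*)$ and $(\alpha^*,\beta^*)$ be the images of $(\lambda,\mu)$ and $(\alpha,\beta)$ under the $*$-operation. Then
$$s_{\lambda/\alpha}\,s_{\mu/\beta}\ \leq_s\ s_{\lambda^*/\alpha^*}\,s_{\mu^*/\beta^*}.$$
In particular, $s_{\lambda^*}s_{\mu^*}-s_\lambda s_\mu$ is Schur positive for all partitions $\lambda$ and $\mu$.
\end{Theorem}

\begin{proof}
Regard the four partitions as profiles, with entries $M\geq\max(\lambda_1,\mu_1)$ in the rows of index at most $0$. The sequences $\lambda^*$ and $\lambda$ agree for large indices, and similarly for the other three partitions. Choose $L$ larger than all the numbers $|\lambda^*_k-\lambda_k|$, $|\mu^*_k-\mu_k|$, $|\alpha^*_k-\alpha_k|$ and $|\beta^*_k-\beta_k|$, for $k\geq 1$. Apply Corollary~\ref{cor:transfer} with $C=\{-L,\ldots,L\}$ and $\sigma(c)=c$. Then
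\begin{align*}
\widetilde\lambda_k&=\lambda_k-\#\{l\in[k-L,k+L]\mid\mu_l-l<\lambda_k-k\},\\
\widetilde\mu_l&=\mu_l+\#\{k\in[l-L,l+L]\mid\lambda_k-k>\mu_l-l\}.
\end{align*}

Let $k\geq1$. The integers $l$ with $\mu_l-l\geq\lambda_k-k$ are those with $l\leq k+\lambda_k^*-\lambda_k$. So the first set above has $L-(\lambda_k^*-\lambda_k)$ elements, and $\widetilde\lambda_k=\lambda^*_k-L$. Similarly, let $l\geq1$. The integers $k$ with $\lambda_k-k>\mu_l-l$ are those with $k\leq l-1+\mu^*_l-\mu_l$, and therefore $\widetilde\mu_l=\mu^*_l+L$.

For $k\leq0$, the condition $\mu_l-l<\lambda_k-k$ is equivalent to $l>k$, so $\widetilde\lambda_k=M-L$. In the same way, $\widetilde\mu_l=M+L$ for $l\leq0$.

The same formulas hold for $(\alpha,\beta)$. Hence the rows of index at most $0$ of $\widetilde\lambda/\widetilde\alpha$ and $\widetilde\mu/\widetilde\beta$ are empty, and these shapes are horizontal translates of $\lambda^*/\alpha^*$ and $\mu^*/\beta^*$. This proves the inequality. The last statement is the case $\alpha=\beta=\emptyset$, for which $\alpha^*=\beta^*=\emptyset$.
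\end{proof}

\begin{Example}\label{ex:decrease}
The intermediate products need not increase. Let $\lambda=(2,2,2)$ and $\mu=\emptyset$. The transfers for $c=1$ and then $c=0$ give
$$\big((2,2,2),\emptyset\big)\longmapsto\big((2,1,1),(1,1)\big)\longmapsto\big((1),(2,2,1)\big)=(\lambda^*,\mu^*).$$
By the Pieri rule,
$$s_1s_{221}=s_{321}+s_{222}+s_{2211},\qquad s_{211}s_{11}=s_1s_{221}+s_{3111}+s_{21111}.$$
So the second step strictly decreases the product. It has the desired effect on the arrays that come from the first step, but not on all the arrays of the intermediate pair. This is why Definition~\ref{def:adapted} keeps track of the initial array.
\end{Example}

\section{Orthogonal and symplectic groups}\label{sec:NL}

The \textit{Newell--Littlewood numbers} are defined in terms of the Littlewood--Richardson coefficients by
$$\NL_{\lambda,\mu,\nu}:=\sum_{\alpha,\beta,\gamma}c^{\lambda}_{\alpha\beta}\,c^{\mu}_{\alpha\gamma}\,c^{\nu}_{\beta\gamma}.$$
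For an orthogonal or symplectic group of sufficiently large rank, $\NL_{\lambda,\mu,\nu}$ is the multiplicity of the irreducible representation indexed by $\nu$ in the tensor product of those indexed by $\lambda$ and $\mu$ \cite{Ko}. We transfer Theorem~\ref{thm:star} to these numbers by the argument that Gao, Orelowitz and Yong \cite{GOY} applied to the inequalities of \cite{LPP}.

\begin{Theorem}
For all partitions $\lambda,\mu,\nu$ we have $\NL_{\lambda,\mu,\nu}\leq\NL_{\lambda^*,\mu^*,\nu}$.
\end{Theorem}

\begin{proof}
By definition, $\NL_{\lambda,\mu,\nu}$ is the coefficient of $s_\nu$ in $\sum_\alpha s_{\lambda/\alpha}s_{\mu/\alpha}$, where $\alpha$ runs over the partitions contained in both $\lambda$ and $\mu$. The $*$-operation fixes the pair $(\alpha,\alpha)$. By Theorem~\ref{thm:star}, each such $\alpha$ is also contained in $\lambda^*$ and $\mu^*$, and $s_{\lambda/\alpha}s_{\mu/\alpha}\leq_s s_{\lambda^*/\alpha}s_{\mu^*/\alpha}$. Summing over $\alpha$ gives the result.
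\end{proof}

\section{Further developments}\label{sec:further}

We mention two questions left open by this work. First, Theorem~\ref{thm:star} implies that the tensor product of the Schur modules indexed by $\lambda$ and $\mu$ embeds in the one indexed by $\lambda^*$ and $\mu^*$. Our proof does not produce such an embedding. It would be interesting to know whether a product of polarization operators, one for each box that is moved, provides one. Second, the proof of Theorem~\ref{thm:main} identifies each Schur coefficient of the difference with the number of arrays outside the image of an explicit injection. A direct description of these arrays could determine which Schur functions occur in $s_{\lambda^*}s_{\mu^*}-s_\lambda s_\mu$.

\appendix
\section{An example of the injection}

Let $\lambda=\nu=(2,2)$, $\mu=\alpha=\beta=\emptyset$ and $N=M=2$. There is one admissible array $F$ with these data, and we normalize it by $F[0,0,0]=0$. Take $C=\{0,1\}$ and $\sigma(c)=c$, so that the chain is $(1,2)\geq(1,1)\geq(0,1)\geq(0,0)$. The table shows the values for $j=1$ and $j=2$ along the zigzag with $t=0$. The values for $j=0$ at these points remain $0$.

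\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$(x,y)$ & $(0,0)$ & $(1,0)$ & $(1,1)$ & $(2,1)$ & $(2,2)$ & outer pair\\
\hline
$G_0=G_1$ & $0,0$ & $2,2$ & $2,2$ & $2,4$ & $2,4$ & $(2,2),\ \emptyset$\\
$G_2=G_3$ & $0,0$ & $2,2$ & $2,3$ & $2,4$ & $2,4$ & $(2,1),\ (1)$\\
$G_4$ & $0,0$ & $1,1$ & $2,3$ & $2,3$ & $2,4$ & $(1),\ (2,1)$\\
\hline
\end{tabular}
\end{center}

At the center $(1,2)$ the set $S_1$ is empty. At $(1,1)$ the set $K$ consists of the single vertex $u^{\rm out}_{1,1}$. At $(0,1)$ the slope is $1$ throughout $K$, so nothing changes. At $(0,0)$ the set $K$ consists of $u^{\rm out}_{0,1}$, $u^{\rm out}_{0,2}$ and the interior vertex $(0,1)\in P$, which is linked to $u^{\rm out}_{0,1}$. The array $G_4$ encodes the tableau of shape $\lambda^*=(1)$ with entry $1$, together with the tableau of shape $\mu^*=(2,1)$ with rows $1\,2$ and $2$.

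\end{document}
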